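\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\ss{\mathfrak s}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\title{Two primes and one number of the form $2^a3^b5^c$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every sufficiently large even integer is the sum of two primes
and one number of the form $2^a3^b5^c$. The bases may be replaced by any three
pairwise coprime integers greater than one, subject to the obvious parity
condition. In Linnik's problem of adding a thin sequence to two primes, this
gives a sequence with $O((\log X)^3)$ terms up to $X$. With powers of two the
best result, even under the Generalized Riemann Hypothesis, needs about
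$(\log X)^5$ terms. We use a recent fourth-moment bound for primes, a large
deviation estimate for products of powers, and a restriction estimate derived
from Selberg's sieve.
\end{abstract}

\section{Introduction}
\label{sec:1}

In what follows $p,p_1,p_2$ are primes. Linnik \cite{Lin1953} proved that there
is a constant $K$ for which every large even $N$ has a representation
\beq
\label{eq:1.1}
N=p_1+p_2+2^{a_1}+\cdots+2^{a_K}.
\eeq
This is the model case of his problem of finding thin sequences $\mathcal A$
such that
\beq
\label{eq:1.2}
N=p_1+p_2+h,\qquad h\in\mathcal A,
\eeq
is soluble for all large $N$ of the right parity; see \cite{KT2005},
Section~5.4. The sequence in \eqref{eq:1.1} has about $(\log X)^K$ terms up
to $X$.

Heath-Brown and Puchta \cite{HP2002} obtained $K=13$, and Pintz and Ruzsa
\cite{PR} obtained $K=8$. Both pairs of authors reached $K=7$ under the
Generalized Riemann Hypothesis (GRH), and Johnston and Trudgian \cite{JT2026}
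lowered this to $6$. Very recently H.~Li and Z.~Liu \cite{LL2026a} proved that
$K=6$ is admissible, and that GRH gives $K=5$. (A formally verified proof of
GRH has since been announced by Alp\"oge \cite{Alp2026}. We do not use it.)
Smaller values are known only under the Elliott--Halberstam conjecture, namely
$K=4$ in \cite{JT2026} and $K=3$ in \cite{OG2026}.

One can also ask for a single summand $h$ composed of small primes. Suppose
that at most $O(X^c)$ even numbers up to $X$ fail to be sums of two primes.
Then a counting argument solves \eqref{eq:1.2} with $h$ free of prime factors
above $(\log N)^B$, for any $B>1/(1-c)$. No value $c>0$ brings $B$ down to $1$
in this way, and we know of no earlier result in which the prime factors of $h$
are bounded. We prove that $2$, $3$ and $5$ suffice.

\begin{Thm}
\label{th:1}
Let $k\geq3$, let $q_1,\ldots,q_k\geq2$ be pairwise coprime, and let
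$7^{1/k}/2<\theta<1$. Every sufficiently large $N\equiv q_1\cdots q_k\pmod2$
has $\gg N(\log N)^{k-2}$ representations
\[
N=p_1+p_2+q_1^{a_1}\cdots q_k^{a_k},\qquad a_i\geq1,\qquad
q_1^{a_1}\cdots q_k^{a_k}\leq N^\theta .
\]
In particular, every sufficiently large even integer is of the form
$p_1+p_2+2^a3^b5^c$.
\end{Thm}

Note that $7^{1/3}/2=0.956\ldots$. For $k=3$ the sequence is as thin as the
sums of three powers of two, which have been reached only under the
Elliott--Halberstam conjecture. The theorem does not lower $K$ in
\eqref{eq:1.1} itself.

We now fix the notation of the proof. Put $X=N$, $L=\log X$ and
$e(u)=e^{2\pi iu}$. Let $w\in C_c^\infty((0,1))$ be a weight as in
\cite{LL2026b}: it satisfies $0\leq w\leq1$, equals $1$ on $[1/8,7/8]$, and is
Gevrey of order $2$ in logarithmic coordinates. Replacing $w(u)$ by
$w(u)w(1-u)$, we may assume that $w(1-u)=w(u)$. Write $I=\int w^2$ and
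\beq
\label{eq:1.3}
S(\alpha)=\sum_pw(p/X)\log p\,e(p\alpha),\qquad
T(\alpha)=\sum_nw(n/X)e(n\alpha).
\eeq
For $P=X^\kappa$ with $\kappa<1/2$, let
$\mathfrak M\subset\mathbb T=\mathbb R/\mathbb Z$ be the union of the disjoint
arcs $\|\alpha-a/q\|\leq P/(qX)$ with $q\leq P$ and $(a,q)=1$. Let
$\mathfrak m$ be its complement.

Let $y$ be a large integer and put $D=(y!)^y$, $g_i=q_i^D$ and
\beq
\label{eq:1.4}
H=\{g_1^{a_1}\cdots g_k^{a_k}\leq X^\theta:\ a_i\geq1\},\qquad
G(\alpha)=\frac1{|H|}\sum_{h\in H}e(h\alpha).
\eeq
Thus $|H|\asymp_yL^k$. For $p\nmid q_1\cdots q_k$ let $t(p)$ be the largest of
the orders of $g_1,\ldots,g_k$ modulo $p$. Let $W$ be the product of the primes
dividing $q_1\cdots q_k$ and of the finitely many primes with $t(p)=1$. Every
prime $p\leq y$ divides $W$, and all of $H$ lies in one class $h_0$ modulo $W$.

We always take $X$ large in terms of $y$. The symbol $o(1)$ denotes a quantity
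such that the upper limit of its modulus, as $X\to\infty$, tends to zero as
$y\to\infty$. All other parameters are fixed before $y$. Implied constants may
depend on them, but depend on $y$ only where this is indicated.

For finitely supported real functions on $\mathbb Z$ put
\[
\langle F,F'\rangle=\frac WX\sum_nF(n)F'(n),\qquad
\|F\|_r^r=\frac WX\sum_n|F(n)|^r,\qquad
\widehat F(\alpha)=\sum_nF(n)e(n\alpha),
\]
\[
AF(n)=\frac1{|H|}\sum_{h\in H}F(n-h),\qquad
A^*F(n)=\frac1{|H|}\sum_{h\in H}F(n+h).
\]
The operators $A$ and $A^*$ multiply $\widehat F$ by $G$ and $\overline G$, and
they do not increase $\|F\|_r$. For a class $b$ modulo $W$ define
\beq
\label{eq:1.5}
v_b(n)=w(n/X)1_{n\equiv b\,(W)},\qquad
f_b(n)=\frac{\varphi(W)}W\,v_b(n)1_{n\text{ prime}}\log n .
\eeq
If $(b,W)=1$, the prime number theorem in progressions gives
\beq
\label{eq:1.6}
\langle f_b,v_b\rangle=I+o(1),\qquad \langle v_b,v_b\rangle=I+o(1).
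\eeq
Since $N-h_0$ is even, there are $b_1,b_2$ coprime to $W$ with
$b_1+b_2+h_0\equiv N\pmod W$. It is enough to prove, for one fixed $y$, that
\beq
\label{eq:1.7}
\mathcal R:=\frac WX\sum_nf_{b_1}(N-n)Af_{b_2}(n)
=\frac WX\int_{\mathbb T}\widehat f_{b_1}\widehat f_{b_2}G\,
e(-N\alpha)\,d\alpha\gg1 .
\eeq

As in \cite{HP2002,PR}, we divide the circle according to the size of $G$. The
set where $|G|$ exceeds a suitable $\lambda<1/7$ has measure below
$X^{-1/2-\delta}$, and there the fourth moment applies. Where $|G|$ is bounded
away from zero, the primes have total square mass at most $8$ times the main
term. The error from this range is therefore at most $7\lambda$ times the main
term. The range where $|G|$ is small is handled by counting closed walks of
length six.

\section{Auxiliary results for exponential sums over primes}
\label{sec:2}

The following theorem is due to OpenAI \cite{OAI2026}.

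\medskip\noindent
{\bf Theorem A.} {\it No Dirichlet $L$-function has a zero with real part
greater than $7/8$.}

\medskip
Li and Liu \cite{LL2026b} proved the next two estimates under the hypothesis
that all such zeros have real part at most some $\Theta<11/12$. By Theorem~A
they hold unconditionally. The first is their Theorem~1. The second is
established in the proof of their Proposition~4.1.

\medskip\noindent
{\bf Theorem B.} {\it There is $\kappa\in(4/9,9/20)$ such that}
\beq
\label{eq:2.1}
\int_{\mathfrak m}|S(\alpha)|^4\,d\alpha\ll X^{5/2}L^{100}.
\eeq

\medskip\noindent
{\bf Theorem C.} {\it Let $0<\kappa<9/20$, and on the arc about $a/q$ put
$V(\alpha)=\mu(q)T(\alpha-a/q)/\varphi(q)$. Then, for some $c>0$,}
\beq
\label{eq:2.2}
\int_{\mathfrak M}|S(\alpha)-V(\alpha)|^2\,d\alpha\ll X^{1-c}.
\eeq

\medskip
From now on $\kappa$ is the number in Theorem~B. With $c_r$ denoting
Ramanujan's sum, we use a variant of the approximation of Heath-Brown
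\cite{HB1985},
\beq
\label{eq:2.3}
\Lambda_0(n)=\sum_{\substack{r\leq X^{1/3}\\(r,W)=1}}
\frac{\mu(r)}{\varphi(r)}c_r(n).
\eeq

\medskip\noindent
{\bf Corollary D.} {\it Fix $\delta>0$. Let $E\subset\mathbb T$ be invariant
under translation by $1/W$ and have measure at most $X^{-1/2-\delta}$. Then, for
$(b,W)=1$,}
\[
\frac WX\int_E\bigl|\widehat f_b-\widehat{v_b\Lambda_0}\bigr|^2\,d\alpha=o(1).
\]

\begin{proof}
Let $\mathcal Q$ be the set of squarefree $q$ with $q/(q,W)\leq X^{1/3}$. Then
\[
\Lambda^*(n):=\sum_{q\in\mathcal Q}\frac{\mu(q)}{\varphi(q)}c_q(n)
=\frac W{\varphi(W)}1_{(n,W)=1}\Lambda_0(n),
\]
and the transform of $w(n/X)\Lambda^*(n)$ is
\[
S^*(\alpha)=\sum_{q\in\mathcal Q}\frac{\mu(q)}{\varphi(q)}
\sum_{\substack{a\bmod q\\(a,q)=1}}T(\alpha-a/q).
\]
If $q\in\mathcal Q$ and $\alpha$ is outside the arc about $a/q$, then
$X\|\alpha-a/q\|\geq X^{1/9}/W$. The corresponding term is then smaller than
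any fixed power of $X$. Hence $S^*=O(1)$ on $\mathfrak m$, and $S^*=V+O(1)$ on
the arcs with $q\in\mathcal Q$. On the other arcs $S^*=O(1)$ and
$V\ll X^{2/3}L$. Cauchy's inequality and Theorems~B and~C now give
\[
\int_E|S-S^*|^2\ll|E|^{1/2}X^{5/4}L^{50}+X^{1-c}+|E|X^{4/3}L^2\ll X^{1-c'}
\]
with $c'>0$. Finally,
\[
\widehat f_b(\alpha)-\widehat{v_b\Lambda_0}(\alpha)
=\frac{\varphi(W)}{W^2}\sum_{j\bmod W}e(-jb/W)(S-S^*)(\alpha+j/W),
\]
and the result follows from the invariance of $E$.
\end{proof}

\section{Auxiliary results for exponential sums over products of powers}
\label{sec:3}

The first lemma is a finite form of the rigidity of simultaneous
multiplication by coprime integers. Its use of Parseval's identity on
translates by $r/Q$ is the idea of Host \cite{Hos1995}; for other quantitative
forms see \cite{BLMV2009}.

\medskip\noindent
{\bf Lemma E.} {\it Let $0<\gamma<1$ and $\delta>0$. For every fixed $y$ and
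all large $X$,}
\beq
\label{eq:3.1}
\operatorname{meas}\{\alpha\in\mathbb T:|G(\alpha)|>\gamma^k+\delta\}
\leq X^{-\theta(\gamma-\delta)}.
\eeq

\begin{proof}
Put $Y=X^\theta$ and fix a small $\eta>0$. In this proof constants may depend
on $y$ and $\eta$. For coprime $g,g'\geq2$, the order of $g'$ modulo $g^m$ is
at least $g^m/C$, with $C$ independent of $m$. Indeed, for $p\mid g$ the
$p$-adic valuation of $g'^{\,t}-1$ exceeds that of $t$ by a bounded amount.

Choose $m$ large, and then $m'$ large in terms of $m$. Put $m_k=m$, $m_j=m'$
for $j<k$, and $Q_j=g_j^{m_j}$. Write $Q^a=Q_1^{a_1}\cdots Q_k^{a_k}$. Let
$\tau\geq Q_k/C$ be the order of $g_{k-1}$ modulo $Q_k$, and put
\beq
\label{eq:3.2}
\mathcal T=\{a\in\mathbb Z_{\geq0}^k:Q^a\leq Y\},\qquad
G^*(\alpha)=\frac1{\tau|\mathcal T|}\sum_{a\in\mathcal T}\sum_{0\leq t<\tau}
e(g_{k-1}^tQ^a\alpha).
\eeq
Let $u$ run over the $O(1)$ numbers $\prod_jg_j^{r_j}$ with $1\leq r_j\leq m_j$.
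For each $t$ the products $ug_{k-1}^tQ^a$ are distinct, and they form a set
which differs from $H$ in $O(L^{k-1})$ elements. Hence $G(\alpha)$ is the mean
of the $G^*(u\alpha)$, up to $O(1/L)$. Since $\alpha\mapsto u\alpha$ preserves
the measure, it is enough to study $G^*$.

Put $n_j=\lfloor\log Y/\log Q_j\rfloor+1$. Then $a_j<n_j$ on $\mathcal T$, and
$|\mathcal T|\sim n_1\cdots n_k/k!$. For a string
$\mathbf a=(a_1,\ldots,a_j)$ with $1\leq j\leq k$, let $G_{\mathbf a}(\alpha)$
be $\tau^{-1}$ times the part of the double sum in \eqref{eq:3.2} in which $a$
begins with $\mathbf a$. Call $\mathbf a$ {\it large} at $\alpha$ if
$|G_{\mathbf a}(\alpha)|>\eta\,n_{j+1}\cdots n_k$. We claim that, for every
$\alpha$,
\beq
\label{eq:3.3}
\#\{r\bmod Q_j:\ \mathbf a\text{ is large at }\alpha+rQ_j^{-a_j-1}\}
\leq Q_j^\eta .
\eeq
The translation multiplies each term by $e(rv/Q_j)$, where
$v=g_{k-1}^t\prod_{i\neq j}Q_i^{a_i}$.

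If $j=k$, the $\tau$ values of $v$ are distinct modulo $Q_k$. By Parseval's
identity the sum of $|G_{\mathbf a}|^2$ over the translates is
$Q_k/\tau\leq C$. This gives \eqref{eq:3.3} when $m$ is large.

If $j<k$, first fix $t$ and all $a_i$ other than $a_k$. Two values $a_k,a_k'$
give congruent $v$ modulo $Q_j$ only if
$Q_k^{a_k}\equiv Q_k^{a_k'}\pmod{g_j^{m'-\tau}}$. The order of $Q_k$ to this
modulus is at least $g_j^{m'-\tau}/(Cm)$. So there are at most $C_mn_k^2/Q_j$
such pairs, where $C_m$ is independent of $m'$. By Parseval's identity, the sum
over $a_k$ has $\ell^2$-norm at most $C_m^{1/2}n_k$ as a function of $r$. By the
triangle inequality the norm of $G_{\mathbf a}$ is at most
$C_m^{1/2}n_{j+1}\cdots n_k$. This gives \eqref{eq:3.3} when $m'$ is large.

Call $a\in\mathcal T$ {\it heavy} at $\alpha$ if all its $k$ initial strings
are large. Group the other points of $\mathcal T$ by their shortest initial
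string which is not large. This gives
\beq
\label{eq:3.4}
|\mathcal T|\,|G^*(\alpha)|\leq\#\{a\text{ heavy}\}+k\eta\,n_1\cdots n_k .
\eeq
For heavy $a$ let $\mathcal S_j$ be the set of $a'<a_j$ for which
$(a_1,\ldots,a_{j-1},a')$ is large. The numbers
$|\mathcal S_1|,\ldots,|\mathcal S_k|$ determine $a_1,\ldots,a_k$ in turn. So
if $\prod_jQ_j^{|\mathcal S_j|}\leq Y^\gamma$ for every heavy $a$, there are at
most $(\gamma^k+\eta)|\mathcal T|$ heavy points. In that case \eqref{eq:3.4}
gives $|G^*(\alpha)|\leq\gamma^k+\eta+2k\,k!\,\eta$.

For any other $\alpha$ there are $a\in\mathcal T$ and sets
$\mathcal S_j\subset[0,a_j)$ with $\prod_jQ_j^{|\mathcal S_j|}>Y^\gamma$, such
that all the strings $(a_1,\ldots,a_{j-1},a')$ with $a'\in\mathcal S_j$ are
large at $\alpha$. Fix $a$ and the $\mathcal S_j$, and order these strings
first by $j$ and then by $a'$. Every string after $(a_1,\ldots,a_{j-1},a')$ has
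$j$th entry greater than $a'$, so its sum has period $Q_j^{-a'-1}$. Hence, by
\eqref{eq:3.3}, adding the condition that this string is large to the
conditions for all later strings multiplies the measure by at most
$Q_j^{\eta-1}$. The set where all of them are large therefore has measure at
most $Y^{-\gamma(1-\eta)}$.

There are at most $\prod_jn_j2^{n_j}\leq Y^\eta$ choices for $a$ and the
$\mathcal S_j$, provided that $m$ and $m'$ are large. The exceptional $\alpha$
thus have measure at most $Y^{-\gamma+2\eta}$. Taking $\eta$ small in terms of
$\delta$ proves the lemma.
\end{proof}

The next lemma, in the tradition of Romanov \cite{Rom1934}, shows that the
primes not dividing $W$ have no influence on average. For a fixed $C\geq1$ and
an integer $\Delta\neq0$ put
\beq
\label{eq:3.5}
\ss(\Delta)=\prod_{p\mid\Delta,\ p\nmid W}\Bigl(1+\frac Cp\Bigr).
\eeq

\medskip\noindent
{\bf Lemma F.} {\it Let $\Delta$ be a product of a bounded number of
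nonconstant polynomials $c_0+c_1h_1+\cdots+c_sh_s$, with integers
$|c_0|\leq X$ and $|c_i|\leq2$ for $i\geq1$. Then}
\[
\frac1{|H|^s}\sum_{\substack{h_1,\ldots,h_s\in H\\\Delta\neq0}}
\bigl(\ss(\Delta)-1\bigr)=o(1).
\]

\begin{proof}
Let $p\nmid W$, and let $g_i$ have order $t(p)$. Split $H$ into
$O_y(L^{k-1})$ progressions with ratio $g_i$. We see that any class modulo $p$
contains a proportion at most $1/t(p)+O_y(1/L)$ of $H$. So $p$ divides $\Delta$
for a proportion $\ll1/t(p)+O_y(1/L)$ of the tuples.

The primes above $L^2$ contribute a factor $1+O(1/L)$ to $\ss(\Delta)$. Expand
the product over the other primes, and put $t(d)=\max_{p\mid d}t(p)$. Up to an
error $O_y((\log L)^C/L)$, the average in the lemma is
\beq
\label{eq:3.6}
\ll\sum_{\substack{d>1\\(d,W)=1}}\frac{\mu^2(d)C^{\omega(d)}}{d\,t(d)}
\leq\sum_{z\geq2}\frac{e^{C\rho(z)}-1}{z(z+1)},\qquad
\rho(z):=\sum_{\substack{p\nmid W\\t(p)\leq z}}\frac1p .
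\eeq

There are $O(m)$ primes modulo which $q_i$ has order $m$, and they are all
$1\bmod m$. Their reciprocals therefore have sum $O(m^{-1}\log2m)$. Let
$z\geq y$ and $Z=\exp(\log^2z)$, and call $m$ $z$-smooth if it has no prime
factor above $z$. Rankin's method gives
\beq
\label{eq:3.7}
\sum_{\substack{m>Z\\m\ z\text{-smooth}}}\frac{\log2m}m
\ll Z^{-1/\log z}\log z\sum_{m\ z\text{-smooth}}m^{-1+2/\log z}
\ll\frac{(\log z)^9}z .
\eeq
If $t(p)\leq z$, the order $m$ of $q_i$ modulo $p$ divides $D$ times a number
at most $z$, so it is $z$-smooth. The primes with $m\leq Z$ number $O(Z^2)$.
Together with \eqref{eq:3.7} this gives $\rho(z)\leq2\log\log z+O(1)$ for
$z\geq y$.

If $1<t(p)\leq y$, then for some $i$ the order $m$ is $y$-smooth and does not
divide $D=(y!)^y$. Hence $m>2^y$, and \eqref{eq:3.7} gives
$\rho(y)\ll(\log y)^9/y$. The last series in \eqref{eq:3.6} is thus
$\ll\rho(y)+\sum_{z>y}z^{-2}(\log z)^{2C}=o(1)$.
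\end{proof}

We also need a case of the theorem on unit equations, due to Evertse
\cite{Eve1984} and to van der Poorten and Schlickewei \cite{PS1991}.

\medskip\noindent
{\bf Theorem G.} {\it Let $\Gamma$ be a finitely generated group of positive
rationals. The equation $x_1+x_2-x_3=1$ has only finitely many solutions in
$\Gamma$ with $x_3\neq x_1$ and $x_3\neq x_2$.}

\medskip
Let $\Gamma$ be generated by $q_1,\ldots,q_k$. When $y$ is large, none of these
finitely many solutions consists of three $D$th powers. Dividing by $h_4$, we
conclude that for elements of $H$
\beq
\label{eq:3.8}
h_1+h_2=h_3+h_4\quad\Longrightarrow\quad\{h_1,h_2\}=\{h_3,h_4\}.
\eeq

\section{Auxiliary results for sieve weights}
\label{sec:4}

Let $\chi$ be real, smooth and supported in $[-1,1]$, with $\chi(0)=1$. Put
$c_\chi=\int_0^1\chi'(u)^2du$; this can be made arbitrarily close to $1$. For a
fixed $0<\varrho<1$ let $R=X^\varrho$ and
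\beq
\label{eq:4.1}
J=\frac{\varphi(W)\log R}{Wc_\chi},\qquad
\nu(n)=J\Biggl(\sum_{\substack{d\mid n\\(d,W)=1}}
\mu(d)\chi\Bigl(\frac{\log d}{\log R}\Bigr)\Biggr)^2\qquad(n\in\mathbb Z).
\eeq
The function $\nu$ is even, and $\nu(p)=J$ for $p>R$. Hence, by \eqref{eq:1.6},
\beq
\label{eq:4.2}
0\leq f_b\leq\frac{c_\chi}\varrho\,v_b\nu,\qquad
\frac WX\sum_{f_b(n)\neq0}\frac{f_b(n)^2}{\nu(n)}
\leq\frac{c_\chi}\varrho I+o(1).
\eeq
Let $\mathbb E_x$ denote the average over the integers $|x|\leq2X$ in any one
class modulo $W$. The following estimate is of Goldston--Y\i ld\i r\i m type,
and we follow Green and Tao \cite{GT2010}, Appendix~D. We give the proof because
the range of $\varrho$ and the power of $L$ both matter here.

\medskip\noindent
{\bf Lemma H.} {\it Let $t_1,\ldots,t_r$ be distinct integers and put
$\Delta=\prod_{i<j}(t_i-t_j)$. Let $m_1,\ldots,m_r\geq1$ have sum $m$, where
$2m\varrho<1$. If $C$ in \eqref{eq:3.5} is large in terms of $m$, then}
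\begin{align}
\label{eq:4.3}
\mathbb E_x\prod_i\nu(x+t_i)^{m_i}&\ll L^{m-r}\ss(\Delta),\\
\label{eq:4.4}
\mathbb E_x\prod_i\nu(x+t_i)&=1+O(\ss(\Delta)-1)+o(1)\,\ss(\Delta).
\end{align}

\begin{proof}
Write $e^u\chi(u)=\int\psi(\xi)e^{-iu\xi}d\xi$, with $\psi$ rapidly decreasing.
Then $\chi(\log d/\log R)=\int\psi(\xi)d^{-z}d\xi$, where $z=(1+i\xi)/\log R$.
Expand the left side of \eqref{eq:4.3} as a sum over $2m$ divisors
$d_j\leq R$, of which $2m_i$ belong to $x+t_i$. Replacing each average over $x$
by its value over a full period costs $O_y(L^mR^{2m}/X)=o(1)$. What remains is
\beq
\label{eq:4.5}
J^m\int_{\mathbb R^{2m}}\prod_j\psi(\xi_j)\prod_{p\nmid W}E_p\,d\xi,\qquad
E_p=\frac1p\sum_{x\bmod p}\ \prod_{i:\,p\mid x+t_i}(1-\beta_i(p)).
\eeq
Here $1-\beta_i(p)$ is the product of $1-p^{-z_j}$ over the $2m_i$ indices $j$
belonging to $i$. We have $\beta_i(p)\ll p^{-1/\log R}$, so the expansion
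converges absolutely.

If $p\nmid\Delta$, then $E_p=1-\sum_i\beta_i(p)/p$, and in any case
$E_p=1+O(1/p)$. Since all $p\nmid W$ exceed $y$,
\beq
\label{eq:4.6}
\prod_{p\nmid W}E_p=\Bigl(1+O\bigl(\ss(\Delta)-1+\ss(\Delta)/y\bigr)\Bigr)
\prod_iZ_i,\qquad Z_i=\prod_{p\nmid W}\Bigl(1-\frac{\beta_i(p)}p\Bigr).
\eeq
For any $j$ belonging to $i$ we have
$1-\beta_i(p)\ll\min(1,(1+|\xi_j|)\log p/\log R)$. We use this for $p\leq R$,
and $\sum_{p>R}p^{-1-1/\log R}\ll1$ for the other primes. Mertens' estimates
give
\[
Z_i\ll(2+|\xi_j|)^{O(1)}\prod_{p\leq R,\ p\nmid W}\Bigl(1-\frac1p\Bigr)
\ll\frac{(2+|\xi_j|)^{O(1)}}J .
\]
This proves \eqref{eq:4.3}, as $J\ll L$.

If all $m_i=1$, it also shows that the error term in \eqref{eq:4.6} is
acceptable for \eqref{eq:4.4}. The main term then splits into $r$ equal double
integrals. Comparing $Z_i$ with $\zeta(1+z+z')/(\zeta(1+z)\zeta(1+z'))$, we
find for fixed $\xi,\xi'$ that
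\[
JZ_i\longrightarrow\frac{(1+i\xi)(1+i\xi')}{c_\chi(2+i\xi+i\xi')}
\qquad(X\to\infty).
\]
The integral of this limit against $\psi(\xi)\psi(\xi')$ is
$c_\chi^{-1}\int_0^1\chi'^2=1$. Dominated convergence proves \eqref{eq:4.4}.
\end{proof}

Take $\varrho=1/25$. By \eqref{eq:4.2}, \eqref{eq:4.3} and Lemma~F, the
quadruples of elements of $H$ with $j$ distinct entries contribute
$O((L/|H|)^{4-j})$ to $\|Af_b\|_4^4$. The same holds for $A^*$, so
\beq
\label{eq:4.7}
\|Af_b\|_4+\|A^*f_b\|_4\ll1 .
\eeq

The next lemma says that $\nu$ does not correlate with the square of an average
over $H$. The case $\sigma=0$ is a form of the generalized von Neumann argument
of Green and Tao \cite{GT2008}. For $\sigma=1$ the set $H$ is too thin for that
argument, and we use a longer trace.

\medskip\noindent
{\bf Lemma I.} {\it Let either $\sigma=0$ and $\varrho<1/8$, or $\sigma=1$ and
$\varrho<1/24$. Put $\nu^+=1+\sigma\nu$. If $F$ is real and supported in one
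class modulo $W$ and in $|n|\leq3X/2$, then, uniformly in $F$,}
\beq
\label{eq:4.8}
\Bigl|\frac WX\sum_n\bigl(\nu(n-\sigma N)-1\bigr)AF(n)^2\Bigr|
\leq o(1)\,\bigl\|A^*(F^2/\nu^+)\bigr\|_2 .
\eeq

\begin{proof}
For each integer $x$ define a real symmetric matrix, indexed by $H$, by
\[
M_x(h,h')=\frac1{|H|}\,\nu^+(x+h)^{1/2}
\bigl(\nu(x+h+h'-\sigma N)-1\bigr)\nu^+(x+h')^{1/2}.
\]
Expand $AF(n)^2$ as an average over $h,h'$, and put $n=x+h+h'$. The sum over
$n$ in \eqref{eq:4.8} becomes
$|H|^{-1}\sum_x\mathbf u_x^TM_x\mathbf u_x$, where
$\mathbf u_x(h)=F(x+h)\nu^+(x+h)^{-1/2}$. Its modulus is at most
\[
\sum_x\|M_x\|\,A^*(F^2/\nu^+)(x),
\]
where $\|M_x\|$ is the operator norm. Only $|x|\leq2X$ in one class modulo $W$
contribute. Put $s=4+2\sigma$. By H\"older's inequality it is enough to prove
that $\mathbb E_x\operatorname{tr}M_x^s=o(1)$. With $h_{s+1}=h_1$, this
quantity is
\beq
\label{eq:4.9}
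\frac1{|H|^s}\sum_{h_1,\ldots,h_s\in H}\mathbb E_x\prod_{i=1}^s
\nu^+(x+h_i)\bigl(\nu(x+h_i+h_{i+1}-\sigma N)-1\bigr).
\eeq
At most $4$ factors $\nu$ occur when $\sigma=0$, and at most $12$ when
$\sigma=1$. So Lemma~H applies to every term of the expanded product.

View $h_1,\ldots,h_s$ as a closed walk with $j$ distinct vertices and $\ell$
distinct undirected edges, loops included. By \eqref{eq:3.8}, different edges
give different shifts $h_i+h_{i+1}-\sigma N$. When $\sigma=1$ these shifts are
negative, so they also differ from the shifts $h_i$. The difference of any two
distinct shifts that occur is a nonconstant polynomial in the $j$ vertices, of
the kind allowed in Lemma~F.

If $j=s$, all the shifts are distinct. We apply \eqref{eq:4.4} to each term.
The main terms cancel because of the factors $\nu-1$, and by Lemma~F the errors
contribute $o(1)$ to \eqref{eq:4.9}.

If $j<s$, we use \eqref{eq:4.3} and Lemma~F. Since $|H|\gg_yL^3$, the walks of
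a given shape contribute
\[
\ll|H|^{j-s}L^{\sigma(s-j)+s-\ell}\ll_yL^{(\sigma-2)(s-j)+j-\ell}.
\]
The walk is connected, so $j-\ell\leq1$. The exponent is therefore at most $-1$,
except possibly when $\sigma=1$, $j=5$ and $\ell=4$. In that case the edges
would form a tree, and each would be traversed at least twice. This is
impossible in six steps.
\end{proof}

We deduce a restriction estimate. It uses $\nu$ as an enveloping sieve, in the
manner of Ramar\'e and Ruzsa \cite{RR2001}.

\medskip\noindent
{\bf Corollary J.} {\it Let $u$ be a fixed real polynomial with $u(0)=0$ and
$0\leq u\leq1$ on $[0,1]$. Then, for $(b,W)=1$,}
\beq
\label{eq:4.10}
\langle u(AA^*)f_b,f_b\rangle
=\frac WX\int_{\mathbb T}|\widehat f_b|^2u(|G|^2)\,d\alpha\leq8I+o(1).
\eeq

\begin{proof}
Denote the left side by $M$. Write $u(t)=tu_1(t)$ and $F=u_1(AA^*)A^*f_b$, so
that $M=\langle AF,f_b\rangle$. The function $F$ is supported in one class
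modulo $W$ and in $|n|\leq3X/2$. By \eqref{eq:4.7},
\[
\|A^*(F^2)\|_2\leq\|F\|_4^2\ll1 .
\]
Also $\|AF\|_2^2\leq M$, because $u^2\leq u$. Take $\varrho<1/8$. Cauchy's
inequality, \eqref{eq:4.2} and Lemma~I with $\sigma=0$ give
\[
M^2\leq\Bigl(\frac{c_\chi}\varrho I+o(1)\Bigr)\frac WX\sum_n\nu(n)AF(n)^2
\leq\Bigl(\frac{c_\chi}\varrho I+o(1)\Bigr)(M+o(1)).
\]
Hence $M\leq c_\chi I/\varrho+o(1)$, and $c_\chi/\varrho$ may be taken
arbitrarily close to $8$.
\end{proof}

\begin{rema}
Without the factor $u(|G|^2)$ the quantity in \eqref{eq:4.10} has order $L$.
Thus all but a bounded part of the square mass of the primes lies where $G$ is
small.
\end{rema}

\section{Proof of Theorem 1}
\label{sec:5}

Since $\theta>7^{1/k}/2$, we can choose $\gamma$ and $\delta>0$ with
\[
\lambda:=\gamma^k+\delta<\frac17,\qquad \theta(\gamma-\delta)\geq\frac12+\delta .
\]
Put $E=\{\alpha:|G(\alpha)|>\lambda\}$. By Lemma~E its measure is at most
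$X^{-1/2-\delta}$. It is invariant under translation by $1/W$, because $H$ lies
in one class modulo $W$.

We first show that, for $(b,W)=1$,
\beq
\label{eq:5.1}
\frac WX\int_E|\widehat f_b-\widehat v_b|^2\,d\alpha=o(1).
\eeq
By Corollary~D we may replace $f_b-v_b$ by $F=v_b(\Lambda_0-1)$. The left side
is then at most
\[
\lambda^{-2}\|AF\|_2^2=\frac{\lambda^{-2}}{|H|^2}\sum_{h,h'\in H}
\frac WX\sum_nF(n)F(n+h-h').
\]
Insert \eqref{eq:2.3} and open the Ramanujan sums. If $\beta=a/r+a'/r'$ is not
an integer, then $\|W\beta\|\geq X^{-2/3}$. The smooth sum of $e(\beta n)$ over
$n\equiv b\pmod W$ is then smaller than any fixed power of $X$. The remaining
terms give, for $t=h-h'$,
\[
\frac WX\sum_nF(n)F(n+t)\ll o(1)+
\sum_{\substack{1<r\leq X^{1/3}\\(r,W)=1}}\frac{\mu^2(r)|c_r(t)|}{\varphi(r)^2}.
\]
The last sum is $O(L)$ for $t=0$. For $t\neq0$ it is
$O(\ss(t)-1+\ss(t)/y)$, with $C=2$ in \eqref{eq:3.5}. Lemma~F and
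$L/|H|=o(1)$ now prove \eqref{eq:5.1}.

Fix a large integer $m$, and put $u(t)=1-(1-t)^m$ and $U=u(AA^*)$. Define
\[
B(F_1,F_2)=\frac WX\int_{\mathbb T}\widehat F_1\widehat F_2\,G\,
e(-N\alpha)\,d\alpha=\frac WX\sum_nF_1(N-n)AF_2(n).
\]
Write $f_i=f_{b_i}$, $v_i=v_{b_i}$ and $d_i=f_i-v_i$. Then
\beq
\label{eq:5.2}
\mathcal R=B(f_1,Uf_2)+B(f_1,(1-U)f_2).
\eeq

Consider the first term. The operator $U$ is a linear combination of shifts by
multiples of $W$ of size $O(X^\theta)$. Its coefficients have sum $u(1)=1$, and
the sum of their moduli is bounded. Therefore
\[
Uv_b(n)=v_b(n)+O(X^{\theta-1}),\qquad AUv_b(n)=v_{b+h_0}(n)+O(X^{\theta-1}).
\]
The form $B(F_1,UF_2)$ is symmetric in $F_1$ and $F_2$. By \eqref{eq:1.6}, the
choice of $b_1,b_2$ and the symmetry of $w$, each of $B(f_1,Uv_2)$,
$B(v_1,Uf_2)$ and $B(v_1,Uv_2)$ equals $I+o(1)$. Hence
\beq
\label{eq:5.3}
B(f_1,Uf_2)=I+B(d_1,Ud_2)+o(1).
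\eeq
In the same way, and by Corollary~J,
\[
\langle Ud_i,d_i\rangle=\langle Uf_i,f_i\rangle-I+o(1)\leq7I+o(1).
\]
We use \eqref{eq:5.1} on $E$ and the bound $|G|\leq\lambda$ elsewhere. Cauchy's
inequality gives
\beq
\label{eq:5.4}
|B(d_1,Ud_2)|\leq\frac WX\int_{\mathbb T}
|\widehat d_1\widehat d_2G|\,u(|G|^2)\,d\alpha\leq7\lambda I+o(1).
\eeq

For the second term in \eqref{eq:5.2}, put $F=(1-U)f_2$. The polynomial
$2mt(1-t)^{2m}$ satisfies the conditions of Corollary~J. Therefore
\beq
\label{eq:5.5}
\|AF\|_2^2=\frac WX\int_{\mathbb T}|\widehat f_2|^2|G|^2(1-|G|^2)^{2m}\,d\alpha
\leq\frac{4I}m+o(1).
\eeq
Take $\nu$ with $\varrho=1/25$ and $c_\chi\leq2$, so that $f_2\leq50\nu$. Then
$F^2/(1+\nu)\ll f_2+(Uf_2)^2$, and \eqref{eq:4.7} gives
\[
\bigl\|A^*\bigl(F^2/(1+\nu)\bigr)\bigr\|_2\ll\|A^*f_2\|_2+\|Uf_2\|_4^2\ll1 .
\]
Now apply Cauchy's inequality, \eqref{eq:4.2}, Lemma~I with $\sigma=1$, and
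\eqref{eq:5.5}. As $\nu(N-n)=\nu(n-N)$, we obtain
\beq
\label{eq:5.6}
B(f_1,F)^2\leq(50I+o(1))\frac WX\sum_n\nu(N-n)AF(n)^2
\leq\frac{200I^2}m+o(1).
\eeq

Combining \eqref{eq:5.2}--\eqref{eq:5.4} with \eqref{eq:5.6}, we arrive at
\[
\mathcal R\geq\Bigl(1-7\lambda-\sqrt{200/m}\Bigr)I+o(1).
\]
Choose $m$ so that the bracket is positive, and then fix $y$ sufficiently large.
This proves \eqref{eq:1.7} for all large $N$. Each representation contributes
$O_y(X^{-1}L^{2-k})$ to $\mathcal R$, and Theorem~\ref{th:1} follows.
\hfill$\square$

\section{Application to Goldbach numbers in thin sequences}
\label{sec:6}

Theorem~\ref{th:1} says that the thin set of numbers
$N-q_1^{a_1}\cdots q_k^{a_k}$ contains a Goldbach number. In fact a positive
proportion of its elements are Goldbach numbers, for every large $N$.

\medskip\noindent
{\bf Proposition.} {\it Under the hypotheses of Theorem~\ref{th:1}, there are
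$\gg(\log N)^k$ numbers $h=q_1^{a_1}\cdots q_k^{a_k}\leq N^\theta$ for which
$N-h$ is a sum of two primes.}

\begin{proof}
Keep the value of $y$ fixed in Section~\ref{sec:5}, and let constants depend on
it. Put $r(n)=\sum_{p_1+p_2=n}\log p_1\log p_2$. By \eqref{eq:1.7},
\[
\sum_{h\in H}r(N-h)\gg X|H|.
\]
The classical upper bound sieve gives $r(n)\ll n\prod_{p\mid n}(1+1/p)$. Hence
$r(N-h)^2\ll X^2\ss(N-h)$, with $C=3$ in \eqref{eq:3.5}. Lemma~F yields
\[
\sum_{h\in H}r(N-h)^2\ll X^2|H|.
\]
By Cauchy's inequality, $r(N-h)>0$ for $\gg|H|$ elements of $H$.
\end{proof}

\begin{rema}
Is every large even integer of the form $p_1+p_2+2^a3^b$? Our argument fails in
two places when $k=2$. Lemma~E only allows $\lambda$ just above $1/4$, whereas
we need $\lambda<1/7$. Moreover $|H|$ then has order $L^2$, and the degenerate
walks in Lemma~I are no longer negligible.
\end{rema}

\end{document}
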